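\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\der}{\mathrm{der}}
\renewcommand{\ss}{\mathrm{ss}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\def\bG{\mathbf{G}}
\def\bM{\mathbf{M}}
\def\bA{\mathbf{A}}
\def\bH{\mathbf{H}}
\def\bP{\mathbf{P}}
\def\bL{\mathbf{L}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}

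\begin{document}

\title{Semisimplicity of low dimensional compatible systems of $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grothendieck and Serre conjectured that the Galois action on the $\ell$-adic cohomology of a smooth projective variety is semisimple. For a motive over $\Q$ of rank at most five, with arbitrary Hodge numbers, we prove the following.
\begin{enumerate}[(i)]
\item The $\ell$-adic realization is semisimple for every prime $\ell$.
\item The mod $\ell$ realization is semisimple for almost all $\ell$.
\end{enumerate}
Over any number field and in any rank, both assertions are obtained when the monodromy has the largest possible semisimple rank at a single prime.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}\label{mr}
Let $X$ be a smooth projective variety over a number field $K\subset\C$. In this article a \emph{motive} of weight $w$ over $K$ is a space $V=eH^w(X(\C),\Q)$, where $e$ is an idempotent induced by an algebraic correspondence defined over $K$. Its \emph{rank} is $\dim V$. Let $\Lambda\subset V$ be the lattice of integral classes. The group $\Gal_K$ acts on $V_\ell:=V\otimes\Q_\ell$ and on $\overline V_\ell:=\Lambda/\ell\Lambda$, and one expects (see \cite{Ta94},\cite{Se94}) that
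\begin{enumerate}[(I)]
\item $V_\ell$ is semisimple for all $\ell$ (the \emph{Grothendieck--Serre conjecture});
\item $\overline V_\ell$ is semisimple for almost all $\ell$, i.e., for all but finitely many $\ell$.
\end{enumerate}
Results in this direction have relied on the geometry of $X$. They concern
\begin{itemize}
\item abelian varieties \cite{Fa83}, and varieties related to them such as hyper-K\"ahler varieties, see \cite{IZ26};
\item parts of the cohomology of Shimura varieties, see \cite{Ne18},\cite{FN19}.
\end{itemize}
The Tate conjecture implies (I) by \cite{Mo19}, and an analogue of (II) for geometric monodromy is proved in \cite{CHT17}.

For a general motive one has the theory of compatible systems. In particular, Hui \cite{Hu23a} obtains irreducibility and big images at almost all primes for four dimensional systems of $\Q$ that have distinct Hodge--Tate numbers and are fully symplectic and odd at one prime. Since Frobenius polynomials only determine $V_\ell^{\ss}$ and $\overline V_\ell^{\ss}$, this theory takes semisimplicity as part of its definitions. We show that in low dimension semisimplicity is automatic, at every prime and for all Hodge--Tate numbers.

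We work with \emph{geometric systems} (Definition \ref{gs}). These are pure compatible systems whose members are not assumed to be semisimple. Denote by $\bG_\lambda$ the algebraic monodromy group of the semisimplification $\rho_\lambda^{\ss}$ and by $\bG_\lambda^{\der}$ the derived group of $\bG_\lambda^\circ$. The rank of $\bG_\lambda^{\der}$ is called the \emph{semisimple rank}.

\begin{thm}\label{mt1}
Let $\{\rho_\lambda\}_\lambda$ be an $n$-dimensional geometric system of $\Q$. Suppose one of the following conditions holds.
\begin{enumerate}[(a)]
\item $n\leq 3$.
\item $n\leq 5$ and the system is polarized.
\item Some $\bG_{\lambda_0}$ is connected of semisimple rank at most one.
\end{enumerate}
Then $\rho_\lambda$ is semisimple for every $\lambda$.
\end{thm}

\begin{cor}\label{mc1}
Assertions (I) and (II) hold for every motive over $\Q$ of rank at most five.
\end{cor}

The corollary applies, for example, to $H^3$ of every threefold over $\Q$ with $b_3\leq 4$, including all Calabi--Yau threefolds with $h^{2,1}=1$. It also applies to the transcendental part of $H^2$ of every surface over $\Q$ whose geometric Picard number is at least $b_2-5$.

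The second theorem places no restriction on the field or on the rank.

\begin{thm}\label{mt2}
Let $X$ be a smooth projective variety over a number field $K$ and $V=H^w(X(\C),\Q)$. Let $\bM\subset\GL_V$ be a reductive $\Q$-subgroup such that $\Gal_K$ acts on $V_\ell$ through $\bM(\Q_\ell)$ for all $\ell$. If $\bG_{\ell_0}$ and $\bM$ have the same semisimple rank for one prime $\ell_0$, then (I) and (II) hold for $V$.
\end{thm}

Hilbert irreducibility gives semisimplicity of $V_\ell$ for the members of a large family outside a thin set that depends on $\ell$. By Theorem \ref{mt2} a single thin set serves for all $\ell$.

\begin{cor}\label{mc2}
Let $m\geq1$ and $d\geq 3$ with $(m,d)\neq(2,3)$. Outside a thin set, the smooth hypersurfaces of degree $d$ in $\mathbb P^{m+1}_K$ satisfy (I) and (II) in every degree.
\end{cor}

\subsection{Remarks and comparisons of techniques}

\subsubsection{The method}
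It is well known that (I) would follow from the vanishing of Bloch--Kato Selmer groups in weight zero, as conjectured in \cite{BK90},\cite{FPR94}. For modular forms we use the vanishing theorems of Kato \cite{Ka04} and of A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW26}, neither of which has a residual hypothesis. The latter extends \cite{NT23}. It holds over CM fields, and so allows odd twists of adjoint representations.

These theorems can be applied once the constituents of $\rho_\lambda$ are known to be modular. At the given prime $\lambda$ we control neither their residual representations nor their parity. However, a polarized representation of dimension at most five that fails to be semisimple has semisimple rank at most one, and this property is independent of $\lambda$ by \cite{Hu13}. We therefore prove modularity at an auxiliary prime and carry it back to $\lambda$. The return step, which adds a modular system and compares semisimple ranks by Goursat's lemma, is taken from \cite[\S3.2]{Hu23a}.

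Theorem \ref{mt2} combines the rank theorems of \cite{Hu13},\cite{Hu15} with the theory of complete reducibility. Subgroups of maximal rank are used in a similar way in \cite{Wi02},\cite{CHT17},\cite{HL20}.

\subsubsection{What is not proved}
Our results fall short of the larger problems that motivate \cite{Hu23a}, namely the $\lambda$-independence of irreducibility, Larsen's maximality conjecture, and the Mumford--Tate conjecture. We prove none of them. The proof of Theorem \ref{mt1}(b) also stops at $n=5$: for $n=6$ it would require, among other things, Selmer groups of Rankin--Selberg products to vanish at every prime.

\subsection{Structure of the article}
Section 2 collects the facts we need on compatible systems, modularity, and Selmer groups. Section 3 proves the results of \S\ref{mr}.

\section{Preliminaries}

\subsection{Compatible systems}
Let $E$ be a number field. The symbol $\lambda$ runs through all finite places of $E$, and $\ell$ denotes the residue characteristic of $\lambda$. Frobenius elements are geometric. The cyclotomic character $\epsilon$ has weight $-2$ and Hodge--Tate number $-1$.

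\begin{defi}\label{gs}
A family of continuous representations $\{\rho_\lambda:\Gal_\Q\to\GL_n(\overline E_\lambda)\}_\lambda$, not assumed semisimple, is a geometric system of weight $w\in\Z$ if there are a finite set $S$ of primes and polynomials $P_p(t)\in E[t]$ for $p\notin S$ with the following properties.
\begin{enumerate}[(a)]
\item If $p\notin S\cup\{\ell\}$, then $\rho_\lambda$ is unramified at $p$ and $\rho_\lambda(\mathrm{Frob}_p)$ has characteristic polynomial $P_p$.
\item Each $\rho_\lambda$ is de Rham at $\ell$, with Hodge--Tate numbers independent of $\lambda$.
\item If $\ell\notin S$, then $\rho_\lambda$ is crystalline at $\ell$ and the crystalline Frobenius has characteristic polynomial $P_\ell$.
\item Every complex absolute value of every root of $P_p$ equals $p^{w/2}$.
\end{enumerate}
The system is polarized if each $\rho_\lambda$ preserves a non-degenerate symmetric or alternating form up to a character.
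\end{defi}

A family satisfying (a), or its analogue over another number field, is a \emph{Serre compatible system}. We may always enlarge $E$.

A motive $V$ over $\Q$ gives a geometric system, by \cite{De74}, \cite{KM74} and the comparison theorems of $p$-adic Hodge theory. This system is polarized. Indeed, an ample class and the Lefschetz decomposition define a polarization of the Hodge structure $H^w(X(\C),\Q)$ which is Galois equivariant up to $\epsilon^{-w}$. Its restriction to the Hodge substructure $V$ is non-degenerate. The induced form on $\overline V_\ell$ is non-degenerate for almost all $\ell$.

Subquotients of $\rho_\lambda^{\otimes a}\otimes(\rho_\lambda^\vee)^{\otimes b}$ are de Rham and pure of weight $(a-b)w$. By class field theory, a de Rham character of $\Gal_\Q$ is a power of $\epsilon$ times a character of finite order. Hence
\begin{equation}\label{char}
\text{a de Rham character of $\Gal_\Q$ of weight zero has finite order.}
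\end{equation}

We use two standard lemmas from representation theory.

\begin{lem}\label{two}
A finite dimensional representation that is not semisimple has a non-split subquotient of length two.
\end{lem}

\begin{proof}
Let $U_0$ be the socle and let $U\supset U_0$ be a subrepresentation with $U/U_0$ irreducible. The extension $U$ is non-split, so its pushout to one of the irreducible summands of $U_0$ is non-split.
\end{proof}

\begin{lem}\label{iso}
Let $U$ be a finite dimensional representation that preserves a non-degenerate symmetric or alternating form up to a character $\mu$. If $U$ is not semisimple, it has an irreducible totally isotropic subrepresentation $r$. The filtration $r\subset r^\perp\subset U$ has graded pieces $r$, $r^\perp/r$, $r^\vee\otimes\mu$, and the form on $r^\perp/r$ is non-degenerate.
\end{lem}

\begin{proof}
An irreducible subrepresentation $r$ is either totally isotropic or non-degenerate, and in the second case $U=r\oplus r^\perp$. If the first case never occurs, then $U$ is semisimple by induction on the dimension. The last assertion is clear.
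\end{proof}

\subsection{Monodromy groups and big images}
The \emph{formal character} of a reductive subgroup $\bG\subset\GL_n$ is the conjugacy class in $\GL_n$ of a maximal torus $\mathbf T$. The \emph{formal bi-character} is the conjugacy class of the pair $\mathbf T'\subset\mathbf T$, where $\mathbf T'$ is a maximal torus of $\bG^{\der}$.

\begin{thm}\label{indep}
Let $\{\phi_\lambda\}_\lambda$ be a semisimple Serre compatible system of a number field.\begin{enumerate}[(i)]
\item \cite{Se81} The number of components of the algebraic monodromy group is independent of $\lambda$.
\item \cite[Theorem 3.19, Remark 3.22]{Hu13} Its formal bi-character, and in particular its semisimple rank, is independent of $\lambda$.
\item \cite[Theorem 1.4]{BH26} For all $\lambda$ above a set of primes of Dirichlet density one, every irreducible constituent of $\phi_\lambda$ is residually irreducible.
\end{enumerate}
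\end{thm}

In (i) and (ii) one may assume that $\phi_\lambda$ is defined over $E_\lambda$, by \cite[Theorem 1.3]{BH26}. Assertion (iii) generalizes \cite{PSW18}.

A representation is \emph{of type A} if all simple factors of its algebraic monodromy group are of type A. This holds whenever the semisimple rank is at most one.

\begin{thm}\label{env}
Let $V$ be a motive over $K$. There is a finite Galois extension $L/K$ such that the following hold for almost all $\ell$.
\begin{enumerate}[(i)]
\item Suppose $V=H^w(X(\C),\Q)$. The algebraic group generated by the one-parameter groups $\exp(t\log u)$, where $u$ runs through the elements of order $\ell$ in the Galois image on $\overline V_\ell^{\ss}$, is semisimple and has the same rank as $\bG_\ell^{\der}$.
\item There is a connected semisimple group that acts semisimply on $\overline V_\ell^{\ss}\otimes\overline\F_\ell$, has the same formal character as $\bG_\ell^{\der}$, and has the same commutant as the commutator subgroup of the image of $\Gal_L$.
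\item Every irreducible constituent of $V_\ell\otimes\overline\Q_\ell$ of type A is residually irreducible.
\end{enumerate}
\end{thm}

Assertion (i) is \cite[Theorem A]{Hu15}. Assertions (ii) and (iii) are \cite[Theorems 1.2 and 3.12]{Hu23b}, applied to subrepresentations of the semisimplified cohomology of $X$; see also the summary in \cite[\S2.3]{Hu23a}.

\subsection{Modularity}
A \emph{newform} means a holomorphic cuspidal newform $f$ of weight $k\geq2$, together with an embedding of its coefficient field in $\overline\Q_\ell$. Its Galois representation $\rho_f$ is normalized to have weight $k-1$. Put
$$A_f^j:=\Sym^{2j}\rho_f\otimes(\det\rho_f)^{-j}\qquad(j\geq0).$$
Thus $A_f^1$ is the trace zero adjoint representation. We identify it with the projectivization of $\rho_f$ through $\PGL_2\cong\SO_3$. If $f$ is not CM, this projective representation has Zariski dense image for every $\ell$ \cite{Ri77}.

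\begin{prop}\label{mod}
Let $\ell>7$ and let $A:\Gal_\Q\to\PGL_2(\overline\Q_\ell)\cong\SO_3(\overline\Q_\ell)$ be continuous and finitely ramified. Suppose that
\begin{enumerate}[(1)]
\item $A$ is crystalline at $\ell$ with Hodge--Tate numbers $-h,0,h$, where $0<h<(\ell-1)/2$;
\item the composite of $A$ with the seven dimensional irreducible representation of $\PGL_2$ is residually irreducible.
\end{enumerate}
Then $A\cong A_f^1$ for a non-CM newform $f$.
\end{prop}

\begin{proof}
By Tate's theorem, $A$ has a finitely ramified lift $s:\Gal_\Q\to\GL_2(\overline\Q_\ell)$. Its restriction to $\Gal_{\Q_\ell}$ also has a crystalline lift (see \cite{Co11} and \cite[\S3.2]{Pat19} for both facts). The two local lifts differ by a character of $\Gal_{\Q_\ell}$. On inertia, this character agrees with a character of $\Gal(\Q(\zeta_{\ell^\infty})/\Q)$. After a twist, $s$ is therefore crystalline at $\ell$, and its Hodge--Tate numbers differ by $h$.

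By (2), the projective image of $\bar s$ is not contained in a Borel subgroup and is not dihedral, $A_4$, $S_4$ or $A_5$. By Dickson's classification it contains a conjugate of $\mathrm{PSL}_2(\F_\ell)$. This group is perfect, so $\Sym^2\bar s$ remains irreducible on $\Gal_{\Q(\zeta_\ell)}$.

By \cite[Proposition 2.5]{CG13}, a finitely ramified two dimensional representation with this residual property is odd, provided that $\ell>7$ and that it is crystalline with distinct Hodge--Tate numbers differing by less than $(\ell-1)/2$. Thus $s$ is odd.

For $\ell\geq5$, an irreducible, odd, finitely ramified two dimensional representation of $\Gal_\Q$ that is de Rham with distinct Hodge--Tate numbers is a twist of some $\rho_f$. This is the case of the Fontaine--Mazur conjecture completed in \cite{Pa22}, after work of Khare--Wintenberger, Kisin, Emerton and others. Hence $A\cong A_f^1$, and $f$ is not CM by (2).
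\end{proof}

\subsection{Selmer groups}
Let $W$ be a finitely ramified $\overline\Q_\ell$-representation of $\Gal_\Q$ that is de Rham at $\ell$. Denote by $H^1_g(\Q,W)$ the space of classes that are unramified at almost all primes and vanish in $H^1(\Q_\ell,W\otimes B_{\mathrm{dR}})$. It contains the Bloch--Kato Selmer group $H^1_f(\Q,W)$. The class of a finitely ramified de Rham extension of $b$ by $a$ lies in $H^1_g(\Q,\Hom(b,a))$.

\begin{thm}\cite[Theorem 14.2(1)]{Ka04}\label{kato}
Let $f$ be a newform of weight $k$, possibly CM, and let $j$ be an integer with $1\leq j\leq k-1$ and $j\neq k/2$. Then $H^1_f(\Q,\rho_f\otimes\epsilon^j)=0$, for every $\ell$.
\end{thm}

Over a sufficiently large coefficient field, a compact subgroup $H\subset\GL_m$ is called \emph{enormous} if the following holds. For each simple $H$-submodule $U$ of the matrix algebra, there is an element $g\in H$ with $m$ distinct eigenvalues such that $U$ is not orthogonal, under the trace form, to the algebra generated by $g$.

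\begin{thm}\cite[main theorem]{AHTW26}\label{ahtw}
Let $F$ be an imaginary CM field, and let $r$ be an $\ell$-adic representation attached to a regular algebraic cuspidal automorphic representation of $\GL_m$ over $F$. Suppose that $r(\Gal_{F(\zeta_{\ell^\infty})})$ is enormous and that the Weil--Deligne representation of $r$ is pure at every finite place. Then $H^1_f(F,\End(r))=0$.
\end{thm}

\begin{prop}\label{van}
For every $\ell$, we have $H^1_g(\Q,W)=0$ in each of the following cases.
\begin{enumerate}[(a)]
\item $W$ has finite image.
\item $W=\rho_f\otimes\chi$ has weight zero, where $f$ is a newform and $\chi$ is a de Rham character.
\item $W=A_f^j\otimes\chi$, where $f$ is a non-CM newform, $j\geq1$, and $\chi$ has finite order.
\item $W=A_f^1\otimes\chi$, where $f$ is a CM newform and $\chi$ has finite order.
\end{enumerate}
\end{prop}

\begin{proof}
The Weil--Deligne representations of $\rho_f$ are pure at all primes, including $\ell$ \cite{Ca86},\cite{Sa97}. So in each case those of $W$ are pure of weight zero. It follows that, for $W^\vee(1)$, Frobenius acts on the kernel of the monodromy operator with weights at most $-2$. Hence
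$$H^0(\Q_p,W^\vee(1))=0\quad(p\neq\ell),\qquad D_{\mathrm{cris}}(W^\vee(1))^{\varphi=1}=0.$$
By local duality \cite[\S3]{BK90}, we get $H^1(\Q_p,W)=H^1_f(\Q_p,W)$ for $p\neq\ell$ and $H^1_g(\Q_\ell,W)=H^1_f(\Q_\ell,W)$. It is therefore enough to show that $H^1_f(\Q,W)=0$. Note that $H^1_f(\Q,W)$ injects into $H^1_f(F,W)$ for every number field $F$.

(a) Choose $F$ such that $\Gal_F$ acts trivially. Then $H^1_f(F,W)$ consists of everywhere unramified homomorphisms $\Gal_F\to W$. These vanish because the class group is finite.

(b) Absorb the finite order part of $\chi$ into $f$, so that $\chi=\epsilon^j$. The weight condition gives $j=(k-1)/2$. Since $k\geq2$ and $j$ is an integer, we have $j\geq1$, and Theorem \ref{kato} applies.

(c) Let $F$ be an imaginary cyclotomic field over which $\chi$ is trivial, and put $r=\Sym^j\rho_f|_{\Gal_F}$. This representation is irreducible. By \cite{NT21} and solvable base change \cite{AC89}, it is attached to a regular algebraic cuspidal representation. Its Weil--Deligne representations are pure.

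We check that $H=r(\Gal_{F(\zeta_{\ell^\infty})})$ is enormous. The group $\Gal_{F(\zeta_{\ell^\infty})}$ contains the commutator subgroup of $\Gal_\Q$, so its image under $A_f^1$ is Zariski dense in $\PGL_2$. The simple $H$-submodules of $\End(r)$ are therefore $A_f^0,\dots,A_f^j$, each occurring once. By density, some $g\in H$ has distinct eigenvalues. The algebra generated by $g$ is the zero weight space in $\End(r)$ of a maximal torus of $\PGL_2$. The trace form is non-degenerate on this algebra, and the algebra meets each $A_f^i$ in a line. So $H$ is enormous.

Theorem \ref{ahtw} now gives $H^1_f(F,\End(r))=0$, and $W|_{\Gal_F}$ is a direct summand of $\End(r)$.

(d) Write $\rho_f=\Ind_L^\Q\psi$ with $L$ imaginary quadratic. Then $A_f^1$ is the sum of a quadratic character and $\Ind_L^\Q(\psi/\psi^c)$. The second summand is a twist, by a power of $\epsilon$, of the representation of a CM newform of weight $2k-1$. Apply (a) and (b).
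\end{proof}

\section{Proofs of the results}

\subsection{Systems of semisimple rank one}
Let $\{\rho_\lambda\}_\lambda$ be a geometric system of $\Q$ of dimension $n$ and weight $w$. Write $\mathbb G_m$ for the group of scalars in $\GL_n$.

\begin{lem}\label{center}
If every irreducible constituent of $\rho_\lambda$ remains irreducible under $\bG_\lambda^\circ$, then
\begin{equation}\label{scal}
\bG_\lambda^\circ\subset\mathbb G_m\cdot\bG_\lambda^{\der}.
\end{equation}
\end{lem}

\begin{proof}
The connected center of $\bG_\lambda^\circ$ acts on each constituent $a$ through a character $z_a$. For two constituents $a$ and $b$, the character $(\det a)^{\dim b}(\det b)^{-\dim a}$ has weight zero. It has finite order by \eqref{char}. Hence $z_a/z_b$ is a torsion character of a torus, and so it is trivial.
\end{proof}

If the semisimple rank is one, conjugation on $\mathrm{Lie}\,\bG_\lambda^{\der}\cong\mathfrak{sl}_2$ defines a homomorphism
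$$A_\lambda:\Gal_\Q\to\mathrm{Aut}(\mathfrak{sl}_2)=\PGL_2(\overline E_\lambda)$$
with Zariski dense image. As a three dimensional representation, $A_\lambda$ is contained in $\End(\rho_\lambda^{\ss})$.

\begin{prop}\label{key}
Suppose that, for a given $\lambda$, the group $\bG_\lambda$ has semisimple rank one and satisfies \eqref{scal}. Then $A_\lambda\cong A_f^1$ for a non-CM newform $f$.
\end{prop}

\begin{proof}
Both hypotheses depend only on the formal bi-character. By Theorem \ref{indep}(ii) they hold at every place of $E$. We proceed in three steps.

\smallskip
\emph{Step 1: the Hodge--Tate numbers of the system are not all equal.}
Suppose they are. The determinant is a de Rham character of weight $nw$, so the common value is $w/2$, which is then an integer. Let $p\notin S$, let $\alpha$ be a root of $P_p$, and put $\beta=\alpha/p^{w/2}$.

At places not above $p$, the number $\beta$ is a unit, by \ref{gs}(a) and the compactness of the Galois images. At places above $p$ it is a unit by \ref{gs}(c), because a crystalline representation with all Hodge--Tate numbers zero has all slopes zero. Its complex absolute values equal $1$ by \ref{gs}(d). By Kronecker's theorem, $\beta$ is a root of unity. Its degree is at most $n[E:\Q]$, so its order is bounded independently of $p$.

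By Chebotarev, the eigenvalues of all elements in the image of $\rho_\lambda^{\ss}\otimes\epsilon^{w/2}$ lie in a fixed finite set. The algebraic monodromy group of this twist is reductive and contains no non-trivial torus, so it is finite. This contradicts the hypothesis on the semisimple rank.

\smallskip
\emph{Step 2: modularity at an auxiliary place $\lambda'$.}
For any $\lambda'$, the Hodge--Tate cocharacter of $\rho_{\lambda'}^{\ss}$ takes values in $\bG_{\lambda'}^\circ$. It is not scalar, by Step 1. By \eqref{scal}, its image in $\PGL_2$ is non-trivial. So $A_{\lambda'}$ has Hodge--Tate numbers $-h,0,h$ with $h>0$. Since $A_{\lambda'}\subset\End(\rho_{\lambda'}^{\ss})$, the integer $h$ is bounded independently of $\lambda'$, and $A_{\lambda'}$ is crystalline for almost all $\lambda'$.

The seven dimensional representation obtained from $A_{\lambda'}$ is irreducible and occurs in $\End(\rho_{\lambda'}^{\ss})^{\otimes3}$. Apply Theorem \ref{indep}(iii) to this tensor system. We obtain places $\lambda'$ of arbitrarily large residue characteristic at which that representation is residually irreducible. At one such place Proposition \ref{mod} applies, and gives $A_{\lambda'}\cong A^1_f$ with $f$ non-CM.

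\smallskip
\emph{Step 3: return to $\lambda$.}
Enlarge $E$ and choose places above $\lambda$ and $\lambda'$, so that $f$ defines a compatible system $\{A^1_{f,\nu}\}_\nu$ over $E$ with $A^1_{f,\lambda'}\cong A_{\lambda'}$. Consider the Serre compatible system
$$\{\rho_\nu^{\ss}\oplus A^1_{f,\nu}\}_\nu .$$
At $\nu=\lambda'$ the second summand is a representation of $\bG_{\lambda'}$, so the semisimple rank is one. By Theorem \ref{indep}(ii) it is also one at $\nu=\lambda$.

The Zariski closure of the image of $(A_\lambda,A^1_{f,\lambda})$ is therefore a proper subgroup of $\PGL_2\times\PGL_2$. It surjects onto both factors. The group $\PGL_2$ is simple and all its automorphisms are inner, so Goursat's lemma gives $A_\lambda\cong A^1_{f,\lambda}$.
\end{proof}

\subsection{Proof of Theorem \ref{mt1}}
Suppose that some $\rho_\lambda$ is not semisimple. By Lemma \ref{two} it has a non-split subquotient with constituents $a$ and $b$. This subquotient is finitely ramified and de Rham, so
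\begin{equation}\label{nonzero}
H^1_g(\Q,\Hom(b,a))\neq0 .
\end{equation}
Here $a\oplus b$ is a direct summand of $\rho_\lambda^{\ss}$, and $\Hom(b,a)$ has weight zero. We shall contradict \eqref{nonzero}.

\medskip
\textbf{(a) and (b).} We claim that the constituents of $\rho_\lambda$, counted with multiplicity, are characters with the following possible exceptions:
\begin{enumerate}[(1)]
\item one two dimensional constituent $\sigma$, and possibly a second one that is a twist of $\sigma$ by a character; or
\item one three dimensional constituent $\sigma$ with image in $\mathrm{GO}_3$.
\end{enumerate}
Under (a) this is clear, because $\rho_\lambda$ is reducible. Under (b), take $r$ as in Lemma \ref{iso}. Then $\dim r\leq2$. If $\dim r=2$, then $r^\vee\otimes\mu$ is a twist of $r$ and $\dim r^\perp/r\leq1$. If $\dim r=1$, then $r^\perp/r$ has dimension at most three and carries a non-degenerate form. The claim follows.

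If all constituents are characters, then $\Hom(b,a)$ has finite image by \eqref{char}. This contradicts Proposition \ref{van}(a).

Otherwise, define $A:\Gal_\Q\to\PGL_2(\overline E_\lambda)$ as follows. In case (1) it is the projectivization of $\sigma$. In case (2), use $\mathrm{GO}_3=\SO_3\times\mathbb G_m$ to write $\sigma$ as the twist of an $\SO_3$-valued representation $A$ by a character. The Zariski closure $\bA$ of the image of $A$ is reductive, so there are three possibilities.

\smallskip
\emph{The group $\bA$ is finite.} Every constituent is then scalar on an open subgroup of $\Gal_\Q$. The character $(\det a)^{\dim b}(\det b)^{-\dim a}$ has finite order by \eqref{char}, so the scalars for $a$ and $b$ agree on a smaller open subgroup. Thus $\Hom(b,a)$ has finite image, which again contradicts Proposition \ref{van}(a).

\smallskip
\emph{The group $\bA^\circ$ is a one dimensional torus.} The normalizer of this torus acts reducibly on the three dimensional representation, so we are in case (1). Moreover $\sigma=\Ind_L^\Q\psi$ for a quadratic field $L$. The character $\psi$ is de Rham, hence comes from an algebraic Hecke character. Since $\bA$ is infinite, the quotient of $\psi$ by its conjugate has infinite order. So $L$ is imaginary and the two Hodge--Tate numbers of $\psi$ are distinct. By Hecke's construction, $\sigma$ is a twist of $\rho_f$ for a CM newform $f$.

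\smallskip
\emph{The group $\bA$ is $\PGL_2$.} Every constituent is irreducible under $\bG_\lambda^\circ$, so \eqref{scal} holds by Lemma \ref{center}. The group $\bG_\lambda^{\der}$ acts trivially on characters and in the same way on $\sigma$ and its twists. It therefore acts faithfully on $\sigma$. Hence it has rank one, and $A=A_\lambda$. By Proposition \ref{key}, there is a non-CM newform $f$ such that $\sigma$ is a twist of $\rho_f$ in case (1), and a twist of $A_f^1$ in case (2).

\smallskip
In the last two possibilities, the twisting characters are de Rham, since each occurs in a tensor product of de Rham representations. The dual of $\rho_f$ is a twist of $\rho_f$, and $A_f^1$ is self-dual. Also, in case (2) at most one of $a,b$ is three dimensional. Thus $\Hom(b,a)$ is one of
$$\chi,\qquad \rho_f\otimes\chi,\qquad A_f^1\otimes\chi,\qquad \chi\oplus(A_f^1\otimes\chi),$$
with $\chi$ a de Rham character. Except in the second case, $\chi$ has weight zero and so has finite order. Proposition \ref{van} now contradicts \eqref{nonzero}.

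\medskip
\textbf{(c).} By Theorem \ref{indep}(i),(ii), the group $\bG_\lambda$ is connected of semisimple rank at most one. By Lemma \ref{center}, its connected center $\mathbf Z$ consists of scalars. So $\Hom(b,a)$ is a representation of $\bG_\lambda/\mathbf Z$. This quotient is trivial, $\SL_2$, or $\PGL_2$. If it is trivial, Proposition \ref{van}(a) contradicts \eqref{nonzero}.

Otherwise $A_\lambda\cong A_f^1$ for a non-CM newform $f$, by Proposition \ref{key}. Since $\rho_f$ is odd, complex conjugation maps to a non-central involution in $\bG_\lambda/\mathbf Z$. The group $\SL_2$ has no such element, so $\bG_\lambda/\mathbf Z=\PGL_2$. Hence $\Hom(b,a)$ is a direct sum of representations $A_f^j$ with $j\geq0$. Proposition \ref{van}(a),(c) contradicts \eqref{nonzero}. \qed

\subsection{Proof of Corollary \ref{mc1}}
Let $V$ have rank $n\leq5$. Assertion (I) is Theorem \ref{mt1}(b). To prove (II), take $\ell$ sufficiently large. The group $\bG_\ell^{\der}$ lies in $\Sp_n$ or $\SO_n$, so its rank is at most two.

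\smallskip
\emph{Suppose the rank is two.} Then $\bG_\ell^{\der}$ contains a maximal torus of $\Sp_4$, $\SO_4$ or $\SO_5$, so its weights on $V_\ell$ are distinct. Let $\Delta$ be the commutator subgroup appearing in Theorem \ref{env}(ii). By that theorem, the commutant of $\Delta$ on $\overline V_\ell^{\ss}\otimes\overline\F_\ell$ is commutative.

If $\overline V_\ell\otimes\overline\F_\ell$ is not semisimple, Lemma \ref{iso} gives a direct summand $r\oplus(r^\vee\otimes\mu)$ of its semisimplification, with $1\leq\dim r\leq2$. The two summands are twists of each other, so they are isomorphic as representations of $\Delta$. The commutant of $\Delta$ is then non-commutative, which is a contradiction. So $\overline V_\ell$ is semisimple.

\smallskip
\emph{Suppose the rank is at most one.} All constituents of $V_\ell\otimes\overline\Q_\ell$ and of $\End(V_\ell)\otimes\overline\Q_\ell$ are of type A. The representation $\End(V_\ell)$ is a Tate twist of the realization of the motive $V\otimes V$. By Theorem \ref{env}(iii), all these constituents are residually irreducible.

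We check that non-isomorphic constituents $a,b$ of $V_\ell\otimes\overline\Q_\ell$ have non-isomorphic reductions. If $\bar a\cong\bar b$, the reduction of some constituent of $\Hom(b,a)$ contains the trivial representation. Being residually irreducible, that constituent is a character $\chi$ with trivial reduction. By \eqref{char}, $\chi$ has finite order, so it factors through $\bG_\ell/\bG_\ell^\circ$. This group has order prime to $\ell$, by Theorem \ref{indep}(i). Thus $\chi=1$ and $a\cong b$.

Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\Q_\ell$. Choose a stable $\mathcal O$-lattice $T_a$ for each isomorphism class of constituents. By the previous paragraph and the density theorem, the map
$$\mathcal O[\Gal_\Q]\longrightarrow R:=\prod_a\End_{\mathcal O}(T_a)$$
is surjective modulo the maximal ideal of $\mathcal O$. It is then surjective by Nakayama's lemma. Since $V_\ell$ is semisimple by (I), the action of $\mathcal O[\Gal_\Q]$ on $\Lambda\otimes\mathcal O$ factors through $R$. The reduction of $\Lambda\otimes\mathcal O$ is thus a module over a product of matrix algebras, and is semisimple. Hence $\overline V_\ell$ is semisimple. \qed

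\subsection{Proof of Theorem \ref{mt2}}
Let $t$ be the semisimple rank of $\bM$. By Theorem \ref{indep}(ii), $\bG_\ell$ has semisimple rank $t$ for every $\ell$.

\medskip
\textbf{(I).} Let $\bH\subset\bM_{\overline\Q_\ell}$ be the Zariski closure of the Galois image on $V_\ell$, and let $\mathbf U$ be its unipotent radical. Then $\bH/\mathbf U=\bG_\ell$ over $\overline\Q_\ell$.

If $\mathbf U\neq1$, the theorem of Borel--Tits \cite{BT71} places $\bH^\circ$ in a proper parabolic subgroup $\bP$ of $\bM^\circ_{\overline\Q_\ell}$. A Levi subgroup of $\bH^\circ$ then embeds in the reductive quotient of $\bP$. That quotient has semisimple rank less than $t$, which is a contradiction. So $\bH$ is reductive and $V_\ell$ is semisimple.

\medskip
\textbf{(II).} For a suitable $N$, extend $\bM^\circ$ to a reductive subgroup scheme of $\GL(\Lambda[1/N])$. Denote its geometric fiber at $\ell\nmid N$ by $\underline M$. The weights of $\underline M$ on $\overline V_\ell\otimes\overline\F_\ell$ do not depend on $\ell$. For large $\ell$, the following two facts therefore hold \cite[\S5]{Se05}.
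\begin{enumerate}[(1)]
\item Let $\bL$ be a Levi subgroup of $\underline M$. A subgroup of $\bL$ that lies in no proper parabolic subgroup of $\bL$ acts semisimply on $\overline V_\ell\otimes\overline\F_\ell$.
\item If $u\in\bL$ is unipotent, then the one-parameter group $x\mapsto\exp(x\log u)$, formed in the general linear group, lies in $\bL^{\der}$.
\end{enumerate}

Let $\Gamma\subset\Gal_K$ be the preimage of $\bM^\circ(\Q_\ell)$. It is normal, and its index is at most the number of components of $\bM$. For large $\ell$ this index is prime to $\ell$. Let $\bP$ be minimal among the parabolic subgroups of $\underline M$ that contain the image of $\Gamma$, and let $\bL$ be a Levi factor of $\bP$.

By minimality, the image of $\Gamma\to\bP\to\bL$ lies in no proper parabolic subgroup of $\bL$. By (1), the resulting representation of $\Gamma$ is semisimple. It has the same characteristic polynomials as $\overline V_\ell$. The restriction of $\overline V_\ell^{\ss}\otimes\overline\F_\ell$ to the normal subgroup $\Gamma$ is also semisimple. By the Brauer--Nesbitt theorem, the two representations of $\Gamma$ are isomorphic.

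Every element of order $\ell$ in the Galois image on $\overline V_\ell^{\ss}$ comes from $\Gamma$. By (2), the group in Theorem \ref{env}(i) is therefore conjugate to a subgroup of $\bL^{\der}$. That group has rank $t$, so $\bL=\bP=\underline M$. By (1), $\Gamma$ acts semisimply on $\overline V_\ell$. Since $[\Gal_K:\Gamma]$ is prime to $\ell$, so does $\Gal_K$. \qed

\subsection{Proof of Corollary \ref{mc2}}
Outside degree $m$, the cohomology groups have dimension at most one. In degree $m$, let $\bM$ be the similitude group of the intersection form on the primitive cohomology. When $m$ is even, multiply it by the group $\mathbb G_m$ acting on the complementary line.

By \cite{Be86}, the Zariski closure of the geometric monodromy of the universal smooth hypersurface contains the symplectic or special orthogonal group of the primitive cohomology. Fix a prime $\ell_0$. Outside a thin set of $K$-points of the base, the $\ell_0$-adic Galois image of the fiber equals the image of the arithmetic fundamental group of the base \cite[\S10.6]{Se89}. For such a fiber, $\bG_{\ell_0}$ and $\bM$ have the same semisimple rank, and Theorem \ref{mt2} applies. \qed

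\end{document}
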